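\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\f}{\mathfrak}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\syp}{\mathfrak{sp}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\nn}{\mathbf n}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
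\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{Polar Actions and Nonnegative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fang, Grove and Thorbergsson classified polar actions of cohomogeneity at least two in positive curvature. They conjectured that an irreducible polar action on a compact simply connected manifold of nonnegative curvature is a quotient of a polar action on a symmetric space. We prove this in every cohomogeneity at least three, and in cohomogeneity two outside an explicit list of multiplicities of type $\tilde C_2$. In that type the conjecture is false: there are infinitely many counterexamples, not even homotopy equivalent to biquotients. They arise from a construction of metrics of nonnegative curvature on all Clifford--Stiefel manifolds.
\end{abstract}

\maketitle

An isometric action is \emph{polar} if some immersed submanifold, a \emph{section}, meets all orbits orthogonally. The classical examples live on symmetric spaces, and it is natural to ask when a curvature bound leaves no others. Fang, Grove and Thorbergsson \cite{FGT} proved that a polar action of cohomogeneity at least two on a compact simply connected manifold of positive curvature is equivariantly diffeomorphic to one on a rank one symmetric space. For nonnegative curvature they conjectured that every irreducible polar action on a compact simply connected manifold is equivariantly diffeomorphic to a quotient of a polar action on a symmetric space. The purpose of this paper is to settle this conjecture. As in their theorem, the acting groups are compact and connected, and the cohomogeneity is at least two.

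A \emph{quotient} of an action is the induced action on the orbit space of a closed normal subgroup that acts freely. The notion of irreducibility was made precise by Fang and Grove \cite{FG}: the action is \emph{irreducible} if its orbit space is not a metric product and its faces have no common point. They show that in nonnegative curvature the orbit space is then a simplex, and that the section has a metric of constant curvature $1$ or $0$ invariant under the polar group. Thus the orbit space is, as an orbifold, a spherical or a Euclidean Coxeter simplex. Only the first kind occurs in positive curvature.

The \emph{multiplicity} of a face is the dimension of the normal spheres of the corresponding stratum. We say that an action has \emph{exceptional multiplicities} if its orbit space is the Euclidean triangle with angles $\pi/2,\pi/4,\pi/4$ (type $\tilde C_2$) and its multiplicities, with that of the hypotenuse in the middle, are up to reversal one of
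\[
(4a+3,4,4b+3)\ \ (a,b\ge0),\quad (1,5,4),\quad (3,2,2),\quad (3,2,3),\quad (5,1,1).
\]
Our main result is the following.

\begin{main}\label{A}
An irreducible polar action of cohomogeneity at least two on a compact simply connected manifold of nonnegative curvature is equivariantly diffeomorphic to a quotient of a polar action on a compact symmetric space, unless it has exceptional multiplicities. In particular, the conjecture holds in all cohomogeneities at least three.
\end{main}

An exception in type $\tilde C_2$ is necessary. For $p,q\ge2$ let
\[
M_{p,q}=\{(A,B)\in\HH^{p\times2}\oplus\HH^{q\times2} : |A|^2+|B|^2=1,\ A^*A-B^*B\in\R\cdot 1\}.
\]
The group $\Sp(p)\times\Sp(q)\times\Sp(2)$ acts by $(aAc^{-1},bBc^{-1})$. Recall that a polar action is \emph{primitive} if the isotropy groups along a chamber generate the group.

\begin{main}\label{B}
The manifold $M_{p,q}$ is simply connected. It has an invariant metric of nonnegative curvature for which the action is polar, irreducible and primitive, of type $\tilde C_2$ with multiplicities $(4p-5,4,4q-5)$. If $p\equiv1$ and $q\equiv2 \bmod 3$, and $p+q\ge18$, then $M_{p,q}$ is not homotopy equivalent to any biquotient. In particular it is not a quotient of a compact symmetric space, and the conjecture is false.
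\end{main}

We do not classify the actions with exceptional multiplicities, and we make no claim as to which of the four sporadic triples give further counterexamples.

Curvature enters the proof of Theorem \ref{A} only through \cite{FG}. The remaining statement is free of curvature assumptions:

\begin{main}\label{C}
Let $M$ be a compact simply connected polar $G$-manifold whose orbit space is, as an orbifold, a spherical or Euclidean Coxeter simplex of dimension at least two. If the multiplicities are not exceptional, then $M$ is equivariantly diffeomorphic to $G\times_LX$ for a homomorphism $L\to G$ and a polar action of $L$ on a symmetric space $X$. Here $X$ has rank one in the spherical case, and is a compact simply connected Lie group in the Euclidean case. Moreover, $M$ is a quotient of a polar action on $G\times X$.
\end{main}

By O'Neill's formula all these manifolds have polar metrics of nonnegative curvature. For such orbit spaces this answers a question of Grove and Ziller \cite{GZ}.

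The metrics in Theorem \ref{B} come from a general construction. Let $P_0,\dots,P_m$, $m\ge1$, be a \emph{Clifford system} on $\R^{2l}$, that is, symmetric matrices with $P_iP_j+P_jP_i=2\delta_{ij}$. Its \emph{Clifford--Stiefel manifold}
\[
M_+=\{z\in\Sph^{2l-1}:\langle P_iz,z\rangle=0 \text{ for all } i\}
\]
is a focal submanifold of the isoparametric family of Ferus, Karcher and M\"unzner \cite{FKM}.

\begin{main}\label{D}
Every Clifford--Stiefel manifold has a metric of nonnegative sectional curvature that is invariant under all orthogonal maps normalizing the span of the $P_i$.
\end{main}

The induced metric on $M_+$ usually has some negative curvature \cite{QTY1}. Qian, Tang and Yan \cite{QTY2} constructed metrics of nonnegative curvature on the other focal submanifold $M_-$, and on $M_+$ for $m=3$. Our metric is a Cheeger deformation \cite{Ch} of the induced one, and the curvature estimate is a form of M\"uter's formula (see \cite{Zi}). The dependence of the topology of $M_{p,q}$ on $p-q$ goes back to Wang \cite{Wa}.

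The spherical case of Theorem \ref{C} reduces quickly to \cite{FGT} and to the work of Kramer and Lytchak \cite{KL}. We know of no earlier treatment of the Euclidean case, and our proof of it does not use buildings. We glue the slice representations to a real form of an affine Kac--Moody algebra. The isotropy algebras then generate a Lie algebra of loops, and its homomorphism to the Lie algebra of $G$ is shown to be given by evaluation at finitely many points. These points determine $X$. The relation between involutions of affine algebras and Hermann actions is known from \cite{HPTT,HG}, and the actions on $X$ are among the Hermann actions described in \cite{Ko}. Our presentation of the loop algebra is modeled on Berman's theorem \cite{Be} for split forms, and the evaluation step on the representation theory of loop algebras, for which see \cite{NSS}.

The paper has six sections. Section 1 contains general facts and the spherical case of Theorem \ref{C}. The Euclidean case occupies Sections 2--4, and the exceptional multiplicities appear only in Section 2. Theorems \ref{D} and \ref{B} are proved in Sections 5 and 6, which are independent of the rest.

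\section{Preliminaries}

Let $M$ be a compact simply connected polar $G$-manifold. There are no exceptional orbits, and a closed chamber $C$ of a section maps isometrically onto $M/G$ \cite{AT,GZ}. We assume that $C$ is a simplex as in Theorem \ref{C}, of dimension $n\ge2$. By \cite{Me}, a metric on a section that is invariant under the polar group extends to a polar metric on $M$. So we may assume that $C$ has constant curvature $1$ or $0$.

Label the faces by $I=\{0,\dots,n\}$. For $J\subsetneq I$, let $K_J$ be the isotropy group along the interior of the intersection of the faces in $J$. We write $H=K_\emptyset$, $K_i$, $K_{ij}$, and so on. Identity components carry a superscript $0$, and Lie algebras are denoted by German letters. The nontrivial part $\nu_J$ of the slice representation of $K_J$ is polar. Its principal orbit is $K_J/H$, and a section $\f a_J$ is spanned by the inner unit normals $\nn_i$, $i\in J$. In particular $K_i/H$ is the unit sphere in $\nu_i$, of dimension $m_i\ge1$. We use three facts.

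\begin{itemize}
\item[(F1)] $M$ is determined up to equivariant diffeomorphism by $C$ and the groups $K_J\subset G$ \cite[Theorem A]{GZ}.
\item[(F2)] $K_J/H$ is connected, and its dimension depends only on the angles of $C$ and the multiplicities. For $J\neq\emptyset$, the group $K_J^0$ is generated by the $K_i^0$, $i\in J$. These are standard properties of polar representations.
\item[(F3)] $\pi_1(G/H)$ is normally generated by the circles $K_i/H$ with $m_i=1$. Consequently $H$ is generated by its normal subgroups $H\cap K_i^0$. The same holds for the action of $K_J^0$ on $\nu_J$.
\end{itemize}

Indeed, the regular part of $M$ is homotopy equivalent to $G/H$, and the only strata of codimension at most two in its complement are those of the faces with $m_i=1$. Thus (F3) follows from general position and the surjection $\pi_1(G/H)\to\pi_0(H)$.

The next lemma lets us work with Lie algebras.

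\begin{lem}[Induction]\label{induction}
Let $X$ be a compact simply connected polar $L$-manifold with the same chamber $C$ and with isotropy groups $L_J$, and assume that the $L_i^0$ generate $L$. Let $\rho:L\to G$ be a homomorphism with $\rho(\f l_\emptyset)=\f h$ and $\rho(\f l_i)=\f k_i$. Suppose that $\rho$ identifies the slice representation of $\f l_i$ with $\nu_i$, preserving $\nn_i$. Then $M$ is equivariantly diffeomorphic to $G\times_LX$, and it is a quotient of a polar action on $G\times X$.
\end{lem}

\begin{proof}
We have $\rho(L_i^0)=K_i^0$, and the stabilizers of $\nn_i$ in these groups correspond. By (F3) and (F2), $\rho(L_\emptyset)=H$ and $\rho(L_J)=K_J$. The map $L_J/L_\emptyset\to K_J/H$ is a covering for dimension reasons. It is trivial over the circles $K_i/H$, hence bijective by (F3).

Therefore $\Gamma=L_J\cap\ker\rho$ does not depend on $J$. It is normal in each $L_i$, hence in $L$, so it acts trivially on $X$. The action $(g,l)(h,x)=(gh\rho(l)^{-1},lx)$ of $G\times L/\Gamma$ on $G\times X$ is polar, and $L/\Gamma$ acts freely. The quotient $G\times_LX$ has chamber $C$ and isotropy groups $K_J$. Now apply (F1).
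\end{proof}

The following is the form of the main theorem of \cite{FGT} that is established there without curvature assumptions on $M$; see the introduction and Section 3 of that paper. In type $C_3$ it relies on \cite{KL}.

\begin{thm}[Fang--Grove--Thorbergsson, Kramer--Lytchak]\label{spherical}
A primitive polar action on a compact simply connected manifold, whose orbit space is a spherical Coxeter simplex of dimension at least two, is equivariantly diffeomorphic to a polar action on a compact rank one symmetric space.
\end{thm}

\begin{proof}[Proof of Theorem \ref{C} in the spherical case]
Let $G'\subset G$ be generated by the $K_i^0$. It is compact, being generated by finitely many compact connected subgroups, and it contains all $K_J$ by (F2) and (F3). So $M'=G'C$ is a fiber of the equivariant map $M\to G/G'$, $gc\mapsto gG'$. It is a compact polar $G'$-manifold with chamber $C$.

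The $K_i^0$ generate the torus $G'/[G',G']$, so their fundamental groups generate a subgroup of finite index in $\pi_1(G')$. This subgroup maps trivially to $\pi_1(M')$, since each $K_i^0$ has a fixed point. As $\pi_1(G'/H)\to\pi_1(M')$ is onto, $\pi_1(M')$ is finite. A connected finite cover $L$ of $G'$ acts on the universal cover $X$ of $M'$, and this action is polar and primitive. Apply Theorem \ref{spherical} and Lemma \ref{induction}.
\end{proof}

\section{Compatibility of the Slice Representations}

In Sections 2--4 we assume that $C$ is flat and that the multiplicities are not exceptional. Let $E$ be the vector space spanned by the $\nn_i$. The Coxeter diagram of $C$ is a connected affine diagram, so it is a tree or a cycle of simple bonds. The words \emph{adjacent} and \emph{connected} refer to this diagram.

For $J\subset J'$, parallel transport along $C$ identifies $\nu_J$ with the span of $K_J\f a_J$ in $\nu_{J'}$. The space $\nu_J$ is the direct sum of the spaces belonging to the components of $J$, and $K_J$ preserves the summands and acts on each with the same orbits as the group of that component.

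Let $J$ be connected with $|J|\ge2$. By \cite{Da,EH} there is a noncompact simple Lie algebra with Cartan decomposition $\f s_J=\f r_J\oplus\nu_J$, in which $\f a_J$ is maximal abelian. Here $\f r_J\subset\so(\nu_J)$ is the Lie algebra of the largest group with the same orbits as $K_J$. The bracket on $\nu_J$ is unique up to a positive factor. The simple restricted roots are positive multiples $\alpha_i$ of the $\nn_i$, and the ratio of two adjacent ones is determined by $\f s_{ij}$. In view of the shape of the diagram, we can choose the factors so that $\alpha_i\in E$ does not depend on $J$. Then $\f s_J\subset\f s_{J'}$ for connected $J\subset J'$. Since $C$ is a simplex,
\begin{equation}\label{relation}
\textstyle\sum_i c_i\alpha_i=0\quad\text{for suitable } c_i>0 .
\end{equation}

Let $\f e_i$ be the image of $\f k_i$ in $\so(\nu_i)$. For adjacent $i,j$, the classification in \cite{Da,EH} gives the following possibilities.

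\begin{center}\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
\hline
$\f s_{ij}$&$(m_i,m_j)$&$\f e_i$&$\f e_j$\\ \hline
type $A_2$ or $G_2$, or $\so(5,\C)$&$(m,m)$&$\so(m+1)$&$\so(m+1)$\\
$\so(2,q+2)$, $q\ge1$&$(1,q)$&$\so(2)$&$\so(q+1)$\\
$\so(2,7)$, $\so(2,8)$&$(1,5)$, $(1,6)$&$\so(2)$&$\su(3)$, resp.\ $\f g_2$\\
$\su(2,q+2)$, $q\ge1$&$(2,2q+1)$&$\so(3)$&$\f u(q+1)$\\
$\syp(2,q+2)$, $q\ge0$&$(4,4q+3)$&$\so(5)$&$\syp(q+1)\oplus\syp(1)$\\
$\so^*(10)$&$(4,5)$&$\so(5)$&$\su(3)$ or $\f u(3)$\\
$\f e_{6(-14)}$&$(6,9)$&$\so(7)$&$\su(5)$ or $\f u(5)$\\ \hline
\end{tabular}
\end{center}

In the first row $m\in\{1,2,4,8\}$, with $m\le2$ in type $G_2$. The third row comes from $\SO(2)\times G_2$ on $\R^2\otimes\R^7$ and $\SO(2)\times\Spin(7)$ on $\R^2\otimes\R^8$. In this row we call the node $j$ \emph{octonionic}. In all other rows the image of $\f k_{ij}$ contains $[\f r_{ij},\f r_{ij}]$.

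\begin{lem}[Faces]\label{faces}
The rank one algebra $\f s_i=\f r_i\oplus\nu_i$ generated by $\nu_i$ in $\f s_{ij}$ does not depend on the neighbor $j$.
\end{lem}

\begin{proof}
It is determined by $\alpha_i$ and $\f r_i\subset\so(\nu_i)$. By the table, $\f e_i$ determines $\f r_i$ unless $\f e_i=\su(3)$. In that case $\f r_i=\so(6)$ if $m_j=1$, and $\f r_i=\f u(3)$ if $m_j=4$. If both occur, then $i$ carries two double bonds. The diagram is then $\tilde C_2$, with the excluded multiplicities $(1,5,4)$.
\end{proof}

In particular, all neighbors of an octonionic node have multiplicity one. For arbitrary $J\subsetneq I$ let $\f s_J=\f r_J\oplus\nu_J$ be the direct sum over the components of $J$. These algebras are nested, and $H$ acts on them by automorphisms. We denote the Cartan involution by $\theta$, the root space of $\alpha_i$ by $V_i$, and the subalgebra generated by the $V_i$, $i\in J$, by $\f n_J$. Then
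\[
\f r_J=\f m_J\oplus\f q_J,\qquad \f q_J=\{x+\theta x:x\in\f n_J\},
\]
where $\f m_J$ is the centralizer of $\f a_J$. It is the sum of its ideals $\f m_i$, $i\in J$, and acts faithfully on $\bigoplus_{i\in J}V_i$.

The $\f m_i$-module $V_i$ is irreducible. If it is of complex type, let $\f t_i\subset\so(V_i)$ be the imaginary scalars, and otherwise put $\f t_i=0$. As one reads off from the Satake diagram, the center of $\f m_J$ acts as $\bigoplus_{i\in J}\f t_i$. Counting dimensions of centers shows that $\f m_i\cap\f m_j\subset\f m_{ij}$ is semisimple.

Let $\f f_i$ be the semisimple ideal of $\f k_i$ that maps isomorphically onto $[\f e_i,\f e_i]$. If $m_i\ge2$, then $\f k_i=\f f_i+\f h$. If in addition $i$ is not octonionic, then for each neighbor $j$ the image of $\f k_i$ in $\f r_{ij}$ contains $[\f r_i,\f r_i]$ as an ideal. Hence
\begin{equation}\label{full}
\f f_i\text{ acts on }\f s_{ij}\text{ as }[\f r_i,\f r_i].
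\end{equation}

\begin{lem}[Right Angles]\label{right}
If $i\neq j$ are not adjacent, then $\f k_{ij}$ acts on $\nu_i\oplus\nu_j$ through $\f r_i\oplus\f r_j$. If $n=2$, then moreover $\f f_i$ acts trivially on $\nu_j$.
\end{lem}

\begin{proof}
Suppose first that no simple ideal of $\f k_{ij}$ acts nontrivially on both summands. The sum of the simple ideals acting nontrivially on $\nu_i$ then fixes $\nn_j$, so it lies in $\f k_i$ and equals $\f f_i$. Thus $\f f_i$ acts trivially on $\nu_j$. The image of $\f k_{ij}$ in $\so(\nu_i)$ contains $\f e_i$ and has the same derived algebra, so it lies in $\f r_i$ by the table.

Now let a simple ideal $\f c$ act nontrivially on both summands. The group $K^0_{ij}$ is transitive on the product of the two unit spheres, and we use the list of linear groups transitive on spheres. If $\f c$ has rank at least two, it is transitive on each sphere, by two inequivalent representations. The only pairs that are transitive on the product are $\f{spin}(8)$ on $\R^8\oplus\R^8$, $\f{spin}(7)$ on $\R^7\oplus\R^8$, and $\su(4)$ on $\R^6\oplus\R^8$. They give a face algebra $\f e$ on $\R^8$ with derived algebra $\f{spin}(7)$ or $\syp(2)$, or equal to $\su(4)$. None of these is in the table.

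So $\f c=\syp(1)$. The image of $\f k_{ij}$ on each summand is $\so(3)$ on $\R^3$, or $\su(2)$ or $\f u(2)$ on $\C^2$, or $\syp(k)\oplus\f c$ on $\HH^k$. By a dimension count the last case occurs at least once, say on $\nu_i$. The factor $\syp(k)$ acts trivially on $\nu_j$. For $k\ge2$ this was just shown, and for $k=1$ it holds because $\SO(4)$ acting diagonally is not transitive on $\Sph^3\times\Sph^3$. Hence $\f e_i$ is the sum of $\syp(k)$ and the projection to $\f c$ of the stabilizer of $\nn_j$. By the table two cases remain.

\smallskip
\emph{Case} (i). The image is $\syp(k)\oplus\f c\oplus\syp(k')$ acting on $\HH^k\oplus\HH^{k'}$.

Then $\f k_{ij}$ acts on $\nu_i$ through $\f e_i=\f r_i$, and likewise on $\nu_j$. It remains to exclude $n=2$. There the diagram is $\tilde C_2$, and the middle node $l$ has multiplicity $4$ or $1$. The first possibility is exceptional. In the second $k=k'=1$, and we denote the three simple ideals by $\f c_i,\f c,\f c_j$. The simple ideals of $\f f_i$ are $\f c_i$ and a diagonal in $\f c\oplus\f c_j$. They form $\so(4)$ in the ideal $\so(5)$ of $\f k_{il}$, so they are conjugate in $G$. If $|\cdot|$ denotes the length of a coroot for an invariant inner product on $\f g$, we get $|\f c_i|^2=|\f c|^2+|\f c_j|^2$. By symmetry $|\f c_j|^2=|\f c|^2+|\f c_i|^2$, a contradiction.

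\smallskip
\emph{Case} (ii). $\f e_i=\f u(2)$, the image of $\f k_{ij}$ on $\nu_i$ is $\so(4)$, and its image on $\nu_j$ is $\so(3)$ or $\f u(2)$.

Here $\f h$ acts on the planes $V_i$ and $V_j$ through its projection to a line in $\f c$, and it rotates them with the same speed. A neighbor $l$ of $i$ has $m_l=2$ and $\f s_{il}=\su(2,3)$. For $n=2$ this gives the excluded triples $(3,2,2)$ and $(3,2,3)$. Let $n\ge3$. If $l$ is adjacent to $j$, then $\f k_{ij}$ acts by derivations on the simple algebra $\f s_{ilj}$. It then acts on $\nu_i$ through $\f r_i=\f u(2)$, a contradiction.

So $l$ is not adjacent to $j$. By \eqref{full}, the line $\f h\cap\f f_l$ rotates $V_i$ nontrivially, and it rotates $V_l$ twice as fast. Hence $\f f_l$ acts nontrivially on $\nu_j$. Since $m_l=2$, the pair $j,l$ also falls under Case (ii). But then $V_l$, $V_j$ and $V_i$ are all rotated with the same speed, again a contradiction.
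\end{proof}

It follows that $\f k_J$ acts on $\nu_J$ through $\f r_J$ for every $J\subsetneq I$. We now look for a common enlargement of the algebras $\f m_J$. Let
\[
\f m=\Bigl\{(A_i)\in\bigoplus_{i\in I}\so(V_i):\text{each pair }(A_i,A_j)\text{ is induced by an element of }\f m_{ij}\Bigr\}.
\]
This Lie algebra acts by derivations on every $\f s_{ij}$. It contains all $\f t_i$, and it contains $\so(V_i)$ if $i$ is octonionic.

An element $x\in\f m_i$ acts on each $V_j$ through $\f s_{ij}$, which defines a tuple $\iota(x)\in\bigoplus\so(V_j)$. An element $\xi\in\f k_i$ acts on $\f s_J$, for $i\in J$, as $q(\xi)+\mu_J(\xi)$ with $q(\xi)\in\f q_i$ and $\mu_J(\xi)\in\f m_J$. The term $q(\xi)$ is determined by $\xi\cdot\nn_i$, and the $\mu_J(\xi)$ are compatible with restriction. So they define a tuple $\mu(\xi)\in\bigoplus\so(V_j)$. Clearly $\mu(\f h)\subset\f m$.

\begin{prop}[Compatibility]\label{compat}
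For all $i$, both $\iota(\f m_i)$ and $\mu(\f k_i)$ lie in $\f m$.
\end{prop}

\begin{proof}
For $n\ge3$, the condition on a pair $j,k$ holds because the tuples are induced by elements of $\f m_{\{i,j,k\}}$. Let $n=2$.

If $i$ is octonionic, then $\iota(\f m_i)$ and $\mu(\f f_i)$ lie in $\so(V_i)\subset\f m$, by Lemma \ref{right}. If $m_i\ge2$ and $i$ is not octonionic, then \eqref{full} and Lemma \ref{right} give
\begin{equation}\label{inh}
\iota[\f m_i,\f m_i]\subset\mu(\f h)\quad\text{and}\quad\mu(\f f_i)\subset\iota(\f m_i).
\end{equation}
The center of $\f m_i$ is central in each $\f m_{ij}$, so $\iota$ maps it into $\bigoplus\f t_j$. In both cases the claim follows from $\f k_i=\f f_i+\f h$.

If $m_i=1$, then $\f m_i=0$ and $\f k_i=\f h\oplus\R\xi$ with $\xi$ central. For $j$ not octonionic, the $j$-component of $\mu(\xi)$ is induced by $\f m_j$ and commutes with $[\f m_j,\f m_j]$ by \eqref{inh}. So it lies in $\f t_j$. For octonionic $j$ it lies in $\so(V_j)$. Hence $\mu(\xi)\in\f m$.
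\end{proof}

The maps $\iota_i=\iota|_{\f m_i}$ are $\f m$-equivariant. For $x\in\f m_i\cap\f m_j\subset\f m_{ij}$, the difference $\delta(x)=\iota_i(x)-\iota_j(x)$ acts trivially on $\f s_{ij}$. Hence $\delta([y,x])=[\iota_i(y),\delta(x)]=0$ for $y\in\f m_i$. As $\f m_i\cap\f m_j$ is semisimple, $\delta=0$, and $\iota$ extends to $\f m_{ij}$.

For $|J|\le2$ we thus have a sum of ideals $\f m=\iota(\f m_J)\oplus\f z_J$, where $\f z_J$ is the kernel of the action on $\f s_J$. Identifying $\f m_J$ with $\iota(\f m_J)$, we obtain nested Lie algebras
\[
\f s_J\oplus\f z_J\ \supset\ \tilde{\f r}_J:=\f r_J\oplus\f z_J=\f m\oplus\f q_J .
\]
The algebra $\tilde{\f r}_i$ acts faithfully on $\bigoplus_j\f s_{ij}$, and $q(\xi)+\mu(\xi)$ acts there as $\xi$. So $\varphi=q+\mu:\f k_i\to\tilde{\f r}_i$ is a homomorphism. These maps agree on $\f h$.

\begin{prop}[Extension]\label{extension}
The maps $\varphi$ on $\f k_i$ and $\f k_j$ extend to a homomorphism $\varphi:\f k_{ij}\to\tilde{\f r}_{ij}$ whose $\f r_{ij}$-component is the slice representation.
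\end{prop}

\begin{proof}
Put $\f z=\f z_{ij}$. We must extend the $\f z$-components $\psi_i:\f k_i\to\f z$ and $\psi_j:\f k_j\to\f z$ to $\f k_{ij}$.

Let $n\ge3$. For $k\ne i,j$, the algebra $\f k_{ij}$ acts on $\f s_{ijk}$ through the direct sum of $\f r_{ij}$ and the centralizer of $\f s_{ij}$ in $\f m_{ijk}$. Letting the second component act on $V_k$, we obtain a homomorphism $\f k_{ij}\to\bigoplus_{k\neq i,j}\so(V_k)$. It extends $\psi_i$ and $\psi_j$. It takes values in $\f z$, since $\f k_i$ and $\f k_j$ generate $\f k_{ij}$.

Let $n=2$ and $I=\{i,j,k\}$, so that $\f z=\f m\cap\so(V_k)$. If $k$ is not octonionic, put $\f d=[\f z,\f z]$. Then $\f d\subset\iota[\f m_k,\f m_k]\subset\mu(\f h)$ by equivariance and \eqref{inh}. If $k$ is octonionic, then $\f z$ is $\so(5)$ or $\so(6)$, and we put $\f d=\mu(\f h\cap\f f_k)$, which is $\su(2)$ or $\su(3)$. In either case $\f d$ lifts to a semisimple ideal $\tilde{\f d}$ of $\f h$ that acts trivially on $\nu_{ij}$. Hence $\tilde{\f d}$ is an ideal of $\f k_{ij}$.

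Now $\psi_i$ is the sum of the projection to $\tilde{\f d}\cong\f d$ and a homomorphism $\chi_i$ from $\f k_i$ to the centralizer $\f c$ of $\f d$ in $\f z$. The same holds for $\psi_j$, and it suffices to extend $\chi_i$ and $\chi_j$. By construction these maps are $H$-equivariant, and $K_i^0$ acts on $\f z$ through the automorphisms $\exp\ad\psi_i(\xi)$, $\xi\in\f k_i$.

We claim that $\f c'=\chi_i(\f k_i)+\chi_j(\f k_j)$ is abelian. The algebra $\f c$ itself is abelian unless $k$ is octonionic with $m_k=5$, and then $\f c=\su(2)$. In this case $\chi_i$ vanishes on $\f h$. It also vanishes on $\f f_i$, by Lemma \ref{right}, since $m_i\geq2$ forces $i$ to be non-adjacent to $k$. So $\chi_i(\f k_i)$ has dimension at most one, and is zero unless $m_i=1$. The same is true for $j$. As $(5,1,1)$ is excluded, only the triple $(1,5,1)$ remains.

For this triple, $K_{ik}^0$ acts as $\SO(2)\times G_2$ on $\R^2\otimes\R^7$, with a section spanned by $e_1\otimes u_1$ and $e_2\otimes u_2$. Some $g\in H\cap K_i^0$ acts as $(-1,\gamma)$, where $\gamma u_1=-u_1$ and $\gamma u_2=-u_2$. The stabilizer in $G_2$ of the associative $3$-plane containing $u_1,u_2$ has Lie algebra $\f d\oplus\f c$, and it acts on this plane as it does on $\f c$. So $g$ acts on $\f c$ by a half-turn. It fixes $\chi_i(\f k_i)$, since $g\in K_i^0$. It fixes $\chi_j(\f k_j)$, since $K_i^0$ acts trivially on the plane $\nu_j$, so that $g$ acts trivially on $\f k_j/\f h$. Both lie on the axis of $g$, which proves the claim.

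Thus $K_i^0$ and $K_j^0$ fix $\f c'$ pointwise. Put $K=K_{ij}^0$. By (F3), $\chi_i$ and $\chi_j$ are invariant under $K\cap K_i$ and $K\cap K_j$ respectively. Recall that for a compact group $K'$, the space $H^2(BK';\R)$ consists of the invariant linear forms on $\f k'$. The group $K$ acts with cohomogeneity one on the unit sphere $\Sph$ of $\nu_{ij}$. Since $\dim\Sph\ge3$, we have $H^2_K(\Sph;\R)=H^2(BK;\R)$. Mayer--Vietoris now gives an exact sequence
\[
H^2(BK)\to H^2(B(K\cap K_i))\oplus H^2(B(K\cap K_j))\to H^2(B(K\cap H)).
\]
Since $\chi_i$ and $\chi_j$ agree on $\f h$, they extend to a homomorphism $\f k_{ij}\to\f c'$.
\end{proof}

Because $K_J$ is transitive on the principal orbits of $\f r_J$ in $\nu_J$, we have
\begin{equation}\label{trans}
\varphi(\f k_J)+\f m=\tilde{\f r}_J\quad\text{and}\quad\varphi^{-1}(\f m)=\f h\qquad(|J|\le2).
\end{equation}

\section{The Affine Algebra}

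For $|J|\le2$ let $\f g_J=\f s_J\oplus\f z_J\oplus(E\ominus\f a_J)$, where the last summand is central. These are nested reductive Lie algebras containing $\f g_\emptyset=\f m\oplus E$, and $y\in E$ acts on $V_i$ by $\langle\alpha_i,y\rangle$. Extend $\theta$ by $+1$ on $\f m$ and by $-1$ on $E$. Let $\omega$ be the composition of $\theta$ with complex conjugation on $\f g_J^\C$.

Choose a maximal abelian subalgebra $\f b\subset\f m$ and a system of positive roots of $\f m$. Then $(\f b\oplus E)^\C$ is a Cartan subalgebra of each $\f g_J^\C$. As simple roots we take those of $\f m$, called \emph{black}, and the lowest weights of the one or two irreducible summands of $V_i^\C$, $i\in J$, called \emph{white}. Let $B$ be the set of all of these for $i\in I$. Choose Chevalley generators $e_\beta$, $f_\beta=-\omega e_\beta$ and $h_\beta$ for $\beta\in B$. Any two elements of $B$ are simple roots of one $\f g_{ij}^\C$. Hence $A=(\gamma(h_\beta))_{\beta,\gamma\in B}$ is a generalized Cartan matrix, and each of its Chevalley--Serre relations holds in one of the $\f g_{ij}^\C$.

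\begin{lem}[Affine Type]
Every indecomposable component of $A$ is of affine type.
\end{lem}

\begin{proof}
Each component contains a white root, since $\f m$ acts faithfully on $\bigoplus V_i$. As $\f b$ acts with trace zero, the sum of the weights of $V_i^\C$ is $(\dim V_i)\alpha_i$, extended by zero on $\f b$. Each weight is a white root plus a sum of black roots. So \eqref{relation} gives a relation $\sum u_\gamma\gamma=0$ with all $u_\gamma\ge0$, and with $u_\gamma>0$ for white $\gamma$. Evaluating on the $h_\beta$ gives $Au=0$. An indecomposable generalized Cartan matrix with a nonzero nonnegative null vector is affine \cite[Theorem 4.3]{Ka}.
\end{proof}

Let $\cD$ be the Kac--Moody algebra of $A$ modulo its center, and put $\cL=[\cD,\cD]$. Then $\cD$ is the sum of $\cL$ and one outer derivation for each component of $A$. The simple roots identify the Cartan subalgebra of $\cD$ with $\C^B$. The injective map $x\mapsto(\beta(x))_\beta$ from $(\f b\oplus E)^\C$ to $\C^B$ extends to compatible embeddings $\f g_J^\C\subset\cD$ that preserve the generators.

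Give $\cD$ the $\Z^I$-grading in which $V_i$ has as its degree the $i$-th basis vector $\epsilon_i$. Every degree that occurs is nonnegative or nonpositive. The part of $\cL$ with degrees supported in $J$ is $\cL\cap\f g_J^\C$. The sum of the entries of a degree is its \emph{height}, and $d\in\cD$ is the derivation that multiplies by the height.

The involution $\omega$ extends to the compact involution of $\cD$. By the Gabber--Kac theorem \cite[Theorem 9.11]{Ka}, the Chevalley--Serre relations define the derived Kac--Moody algebra. So $\theta$ extends to an involution of $\cL$, which reverses degrees and commutes with $\omega$. Let $\cK$ be the real Lie algebra of elements of $\cL$ fixed by both $\theta$ and $\omega$. If $\f n$ is the real subalgebra generated by all $V_i$, then
\[
\cK=\f m'\oplus\{x+\theta x:x\in\f n\},\qquad \f m'=\f m\cap\cL .
\]
The algebra $\cK+\f m$ contains all $\tilde{\f r}_J$.

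A $\theta$-orbit of components of $A$ gives an ideal of $\cL$ invariant under the real structure $\theta\omega$. This ideal contains some $V_i$, and hence all of them, since $\f s_{ij}$ is simple for adjacent $i,j$. Thus $A$ has either one component or two components interchanged by $\theta$.

\begin{prop}[Loop Algebra]\label{loop}
There are a compact semisimple Lie algebra $\f u$ and involutions $\theta_0,\theta_1$ of $\f u$, with $\sigma=\theta_1\theta_0$ of finite order $N$, such that $\cL$ is the algebra of $\f u^\C$-valued Laurent polynomials $u$ in $z=e^{\ii\pi t/N}$ with $u(t+2)=\sigma u(t)$. The height is the degree in $z$, the map $\omega$ is pointwise conjugation, and $(\theta u)(t)=\theta_0u(-t)$. Hence $\cK$ consists of the $\f u$-valued trigonometric polynomials in $z$ with
\[
u(-t)=\theta_0u(t),\qquad u(2-t)=\theta_1u(t).
\]
The space $\ii E$ consists of constant loops on which $\theta_0=\theta_1=-1$.
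\end{prop}

\begin{proof}
Suppose that $A$ has one component. The statements about $\f u$, $\sigma$, the height and $\omega$ are Kac's realization theorem \cite[Theorems 8.5 and 8.7]{Ka}. By \cite[Lemma 8.6]{Ka}, every ideal of $\cL$ has the form $g(z^N)\cL$. So the maximal ideals are the kernels of evaluations, and they are parametrized by $w=z^N\in\C^*$.

Since $\theta$ reverses the height, it permutes them by a map $w\mapsto c/w$. It commutes with $\omega:w\mapsto1/\bar w$, so $|c|=1$. After a translation in $t$ we have $c=1$. Then $\theta$ induces an involution $\theta_0$ of $\f u$ by evaluation at $z=1$, and $\theta(z^jx)=z^{-j}\theta_0x$. In particular $\theta_0\sigma\theta_0=\sigma^{-1}$, and we put $\theta_1=\sigma\theta_0$.

If there are two components, realize the first by $(\f u',\sigma')$ and transport this realization by $\theta$ to the second. This gives $\f u=\f u'\oplus\f u'$ and $\sigma=\sigma'\oplus\sigma'^{-1}$, with $\theta_0$ interchanging the summands. The last statement holds since $E\subset\cL$ has height zero and $\theta=\omega=-1$ on $E$.
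\end{proof}

Let $\hat{\f k}$ be the Lie algebra generated by the $\f k_J$, $|J|\le2$, subject only to their own brackets and inclusions. We have homomorphisms
\[
\rho:\hat{\f k}\to\f g,\qquad\varphi:\hat{\f k}\to\cK+\f m,
\]
where $\rho$ is given by the inclusions $\f k_J\subset\f g$. In particular the $\f k_J$ embed in $\hat{\f k}$. Put $\cK'=\varphi(\hat{\f k})$.

\begin{prop}[Presentation]\label{presentation}
We have $\cK'+\f m=\cK+\f m$ and $\varphi^{-1}(\f m)=\f h$. In particular $\f h_0=\ker\varphi$ is contained in $\f h$.
\end{prop}

\begin{proof}
First, $\f n$ is generated by $\bigoplus V_i$ subject only to the relations that hold in the $\f n_{ij}$. To see this, let $\tilde{\f n}$ be the algebra defined by these relations, and let $\f m_+$ be the sum of the positive root spaces of $\f m^\C$. Then $\f m_+\ltimes\tilde{\f n}^\C$ is generated by the $e_\beta$, and these satisfy the Serre relations. By Gabber--Kac these relations define $\f m_+\ltimes\f n^\C$. So the natural surjection $\tilde{\f n}\to\f n$ is an isomorphism.

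Filter $\cK+\f m$ by the largest height that occurs in an element. The associated graded algebra is $\f m\ltimes\f n$. By \eqref{trans}, the filtration $F$ pulled back to $\f k_J$ has graded algebra $\f h\ltimes\f n_J$. Thus $F_k\f k_J$ is spanned by brackets of at most $k$ elements of the spaces $F_1\f k_i$, $i\in J$, for $k\geq1$.

Filter $\hat{\f k}$ by $F_0=\f h$ and by letting $F_k$ be the span of the brackets of at most $k$ elements of $\sum_iF_1\f k_i$. The maps $\f k_J\to\hat{\f k}\to\cK+\f m$ preserve the filtrations. The positive part $\operatorname{gr}_+\hat{\f k}$ is generated by the images of the $V_i$, and it receives compatible maps from the $\f n_{ij}$. So there is a surjection $\f n\to\operatorname{gr}_+\hat{\f k}$, whose composition with $\operatorname{gr}_+\varphi$ is the identity of $\f n$. Hence $\operatorname{gr}_+\varphi$ is an isomorphism, and both claims follow.
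\end{proof}

Consequently $\rho$ induces a homomorphism
\[
\bar\rho:\cK'\to\rho(\hat{\f k})/\rho(\f h_0)
\]
onto a compact Lie algebra.

\begin{lem}\label{inner}
We have $\cK'\subset\cK$, and therefore $\cK'+\f m'=\cK$.
\end{lem}

\begin{proof}
If $A$ has one component, then $\cD=\cL\oplus\C d$ and $\theta d=-d$. As $\theta$ fixes $\f m$, we get $\f m\subset\cL$.

Suppose there are two components. Since $\theta$ interchanges them and fixes $\f m$, there are no black roots. Each $V_i^\C$ is a sum of two lines, one in each component. So $\f m$ is abelian, $\f s_i=\f{sl}(2,\C)$, and $\varphi(\f k_i)\supset\f r_i=\su(2)$. The $\f r_i$ generate $\cK$, which is isomorphic to the compact form of the loop algebra $\cL'$ of the first component. Thus $\cK\subset\cK'$.

The kernel of $\bar\rho$ on $\cK$ has finite codimension and does not contain $\f r_i$. Its complexification is a nonzero proper ideal $g(z^N)\cL'$, invariant under $\cK'$. If $\cK'\ne\cK$, then $\cK'$ contains an outer derivation of $\cL'$, and the ideal is invariant under $d$. This forces $g$ to be a monomial, so the ideal is not proper, a contradiction.
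\end{proof}

\section{Evaluation and the Symmetric Model}

For a finite set $S\subset[0,1]$, let $\cK_S$ be the ideal of loops in $\cK$ that vanish on $S$.

\begin{prop}[Evaluation]\label{evaluation}
There is a finite set $S\supset\{0,1\}$ such that $\cK_S\subset\cK'$ and $\bar\rho(\cK_S)=0$.
\end{prop}

\begin{proof}
The subalgebra $\cQ=\ker\bar\rho$ has finite codimension in $\cK$. We must show that it contains some $\cK_S$.

\smallskip
\emph{Step} 1. There is a nonzero $f\in R:=\R[\cos\pi t]$ with $f\cK\subset\cQ$.

The set $\{\xi\in\cK:[\xi,\cK]\subset\cQ\}$ is an $R$-submodule of $\cK$, since $[f\xi,\eta]=[\xi,f\eta]$. It has finite codimension, as it contains the kernel of the representation of $\cQ$ on $\cK/\cQ$. So it contains $f_1\cK$ for some $f_1\ne0$, and $f_1[\cK,\cK]\subset\cQ$. Since $\cK$ is finitely generated as a Lie algebra, the submodule $[\cK,\cK]$ has finite codimension too. So it contains some $f_2\cK$, and we take $f=f_1f_2$.

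\smallskip
\emph{Step} 2. The elements $x+\theta x$, where $x\in\f n$ is homogeneous of $L^2$-norm at most one, form a bounded set in $\cK/\cQ$.

Let $\f m''$ be the orthogonal complement of $\varphi(\f h)$ in $\f m'$. Then $\cK=\cK'\oplus\f m''$, so $\cK/\cQ\cong\bar\rho(\cK')\oplus\f m''$. We give the first summand an invariant inner product. For a degree $\lambda=\sum\lambda_i\epsilon_i$, put $\bar\lambda=\sum\lambda_i\alpha_i\in E$ and $\cK_\lambda=\cK\cap(\cL_\lambda+\cL_{-\lambda})$.

For each $i$ choose $\xi\in\f k_i$ with $\exp(\xi)\nn_i=-\nn_i$. The derivation $\ad\varphi(\xi)$ is locally finite. Its exponential $\gamma_i$ preserves $\cK$, $\cK'$, $\cQ$ and the $L^2$-norm. On $E\oplus\R d$ it fixes the hyperplane centralizing $\f s_i$ and sends $\nn_i$ to $-\nn_i$. So $\gamma_i$ preserves $\f m'$, hence $\f m''$, and acts isometrically on $\cK/\cQ$. It maps $\cK_\lambda$ onto $\cK_{r_i\lambda}$, where
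\[
r_i\lambda=\lambda-2\,\frac{\langle\bar\lambda,\alpha_i\rangle}{\langle\alpha_i,\alpha_i\rangle}\,\epsilon_i .
\]
Suppose that $\lambda$ is positive and $\bar\lambda\ne0$. Then $\langle\bar\lambda,\alpha_i\rangle>0$ for some $i$ with $\lambda_i>0$. Unless $\lambda$ is a multiple of $\epsilon_i$, the degree $r_i\lambda$ is positive and of smaller height. So a product of the $\gamma_i$ carries $\cK_\lambda$ into one of the finite dimensional spaces $\f q_i$. This gives a uniform bound for all $\lambda$ with $\bar\lambda\ne0$.

Now let $x\in\f n$ have norm at most one and degree $\lambda$ with $\bar\lambda=0$. Fix a basis $v_a$ of $\bigoplus V_i$ with $v_a\in V_{i(a)}$. Then $x=\sum_a[v_a,y_a]$ with $y_a\in\f n$ of degree $\lambda-\epsilon_{i(a)}$. The norms of the $y_a$ can be bounded independently of $\lambda$, because multiplication by $z^N$ is an isometry commuting with the $\ad v_a$. Put $\xi=v_a+\theta v_a$ and $\eta=y_a+\theta y_a$. Then
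\[
[v_a,y_a]+\theta[v_a,y_a]\in[\xi,\eta]+\cK_{\lambda-2\epsilon_{i(a)}},
\]
where the second term has bounded norm and is covered by the previous case. Also by that case, $\xi=\xi'+A_1$ and $\eta=\eta'+A_2$ with $\xi',\eta'\in\cK'$ and $A_1,A_2\in\f m''$, where $\bar\rho\xi'$, $\bar\rho\eta'$, $A_1$ and $A_2$ are bounded. Each term in
\[
[\xi,\eta]=[\xi',\eta']+[A_1,\eta]+[\xi,A_2]-[A_1,A_2]
\]
is therefore bounded in $\cK/\cQ$. This completes Step 2.

\smallskip
\emph{Step} 3. Let $S$ consist of $0$, $1$ and the zeros of $f$ in $[0,1]$. Let $\ell$ be a linear form on $\cK$ that vanishes on $\cQ$. Extend it complex linearly, and put $\Lambda(u)=\ell(u+\theta u)$ for $u\in\cL$. Then $\Lambda(f\cL)=0$, where $f$ is a Laurent polynomial in $w=z^N$.

For $u$ of fixed height, the two-sided sequence $\Lambda(w^ku)$, $k\in\Z$, satisfies the linear recurrence given by $f$. It is bounded by Step 2, since the dimensions of the spaces of fixed height are bounded. Hence it is a linear combination of the sequences $w_\nu^k$, where the $w_\nu$ are the zeros of $f$ on the unit circle. Thus $\Lambda$ vanishes on $\prod_\nu(w-w_\nu)\cL$. This ideal contains $\cK_S$, by the symmetries in Proposition \ref{loop}. So $\ell(\cK_S)=0$ for all $\ell$, and $\cK_S\subset\cQ$.
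\end{proof}

Write $S=\{0=t_0<\dots<t_r=1\}$ and $\tau_j=t_j-t_{j-1}$. Let $U$ be the simply connected group with Lie algebra $\f u$, and let $U_0,U_1$ be the connected fixed groups of $\theta_0,\theta_1$. The group
\[
L_S=U_0\times U^{r-1}\times U_1\quad\text{acts on}\quad X=U^r\quad\text{by}\quad (g\cdot x)_j=g_{j-1}x_jg_j^{-1}.
\]
Fix an inner product on $\f u$ invariant under $U$, $\theta_0$ and $\theta_1$. Give the $j$-th factor of $X$ the corresponding bi-invariant metric multiplied by $1/\tau_j$. Evaluation on $S$ is a homomorphism $\ev:\cK\to\f l_S$, and it is onto by trigonometric interpolation. Define
\[
x:E\to X,\quad x(y)=\bigl(\exp(\tau_j\ii y)\bigr)_j,\qquad C'=\{y:\pi/N+\langle\alpha_i,y\rangle\ge0\text{ for all }i\}.
\]
The simplex $x(C')$ has the same angles as $C$. After scaling $X$ we may identify the two.

\begin{lem}[Model]\label{model}
The action of $L_S$ on $X$ is polar, with section $x(E)$ and chamber $x(C')$. Along the open face $J$, $|J|\le2$, evaluation identifies the isotropy algebra with $\cK\cap\tilde{\f r}_J$. The slice representation there is the adjoint action on $\ii(\nu_J+E)$.
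\end{lem}

\begin{proof}
Put $a=\ii y$ and $D=\frac{d}{dt}+\ad a$. The solutions of $D\zeta=0$ satisfy $\zeta(t_j)=\Ad(x_j^{-1})\zeta(t_{j-1})$, where $x_j=x(y)_j$. So the isotropy algebra at $x(y)$ consists of the values on $S$ of the $\f u$-valued solutions with $\theta_e\zeta(e)=\zeta(e)$ for $e=0,1$.

In the right trivialization, the action field of $(\xi_0,\dots,\xi_r)$ has components $\xi_{j-1}-\Ad(x_j)\xi_j$. Summation by parts shows that the normal space of the orbit consists of the vectors $(\tau_j\zeta(t_{j-1}))_j$, where $D\zeta=0$ and $\theta_e\zeta(e)=-\zeta(e)$ for $e=0,1$. The isotropy algebra acts on these by the pointwise bracket.

Since $\theta_ea=-a$, a solution with $\theta_e\zeta(e)=\pm\zeta(e)$ for $e=0,1$ satisfies $\zeta(2e-t)=\pm\theta_e\zeta(t)$. It is therefore periodic. As it solves an equation with constant coefficients, it lies in $\cL$. So the isotropy algebra and the normal space are the $(\pm1)$-eigenspaces of $\theta$ in the $\omega$-fixed part of $\ker D\subset\cL$.

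On $\cL_\lambda$ the operator $D$ is multiplication by $\ii\sum_i\lambda_i(\pi/N+\langle\alpha_i,y\rangle)$. For $y$ in the open face $J$ of $C'$, its kernel is the part of $\cL$ with degrees supported in $J$. This gives the stated isotropy algebras and slices.

For $y$ in the interior of $C'$, the normal space is $\ii E$, which is the tangent space of the flat $x(E)$. So $x(E)$ meets every orbit. It does so orthogonally, because the constants in $\ii E$ are solutions for every $y$. The interior points of $C'$ are regular and its boundary points are singular, so $x(C')$ is a chamber.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C} in the Euclidean case]
Let $L$ be the connected subgroup of $G\times L_S$ with Lie algebra $\f l=(\rho,\ev\varphi)(\hat{\f k})$. We first check that it is compact. The pairs in $K_i\times(L_S)_i$ whose two entries act in the same way on all $\nu_{ij}$ form a compact group. By Lemma \ref{model} and the faithfulness of $\tilde{\f r}_i$, its Lie algebra is $(\rho,\ev\varphi)(\f k_i)$. The identity components of these groups generate $L$, so $L$ is compact.

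Let $L$ act on $X$ through $L_S$. We have $\cK'+\f m'=\cK$, and $\f m'$ fixes the section pointwise. So $L$ has the same orbits as $L_S$, and it acts in a polar fashion with chamber $C$.

We claim that $\f l_J=(\rho,\ev\varphi)(\f k_J)$ for $|J|\le1$. One inclusion is clear. Conversely, let $\xi\in\hat{\f k}$ be such that $\ev\varphi(\xi)$ lies in the isotropy algebra of the face $J$. Then $\varphi(\xi)\in\cK_S+\tilde{\f r}_J$. We have $\cK_S\subset\cK'$, and $\cK'\cap\tilde{\f r}_J=\varphi(\f k_J)$ by \eqref{trans} and Proposition \ref{presentation}. Hence $\xi=\eta+\zeta$ with $\eta\in\f k_J$ and $\varphi(\zeta)\in\cK_S$. By Proposition \ref{evaluation}, $\rho(\zeta)\in\rho(\f h_0)$. After moving an element of $\f h_0\subset\f k_J$ from $\zeta$ to $\eta$, we have $\rho(\zeta)=0$ and $\ev\varphi(\zeta)=0$. This proves the claim.

Thus the projection $L\to G$ maps $\f l_\emptyset$ onto $\f h$ and $\f l_i$ onto $\f k_i$, and the $L_i^0$ generate $L$. The slice representations agree by Lemma \ref{model} and the definition of $\varphi$. Lemma \ref{induction} completes the proof.
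\end{proof}

By the result of \cite{FG} quoted in the introduction, Theorem \ref{A} follows from Theorem \ref{C}.

\section{Clifford--Stiefel Manifolds}

We write $\kappa(X,Y)=\langle R(X,Y)Y,X\rangle$ for the unnormalized curvature of the induced metric on $M_+$. The span of the $P_iP_j$, $i<j$, is the Lie algebra of a compact connected group $S$, an image of $\Spin(m+1)$, which preserves $M_+$. Let $Q$ be the invariant inner product for which the $P_iP_j$ are orthonormal. The key observation is that the negative part of $\kappa$ on any plane is controlled by a single Killing field of constant length.

\begin{lem}[Curvature Bound]\label{bound}
For any $X,Y$ tangent to $M_+$ at a point, there is a $\xi$ in the Lie algebra of $S$ such that $Q(\xi,\xi)=1$, $\xi^2=-1$, and $\kappa(X,Y)\ge-\langle\xi X,Y\rangle^2$.
\end{lem}

\begin{proof}
The vectors $P_iz$ form an orthonormal normal frame of $M_+$ in the sphere. Put $a_i=\langle P_iX,X\rangle$, $b_i=\langle P_iY,Y\rangle$ and $c_i=\langle P_iX,Y\rangle$. The Gauss equation reads
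\[
\kappa(X,Y)=|X\wedge Y|^2+\sum_{i=0}^m(a_ib_i-c_i^2).
\]
After an orthogonal change of the $P_i$, the two vectors $a-b$ and $c$ in $\R^{m+1}$ have vanishing entries for $i\ge2$. The terms with $i\ge2$ are then equal to $a_i^2\ge0$.

Write $\R^{2l}=\R^l\oplus\R^l$ so that $P_0(x_1,x_2)=(x_1,-x_2)$ and $P_1(x_1,x_2)=(x_2,x_1)$. For $X=(x_1,x_2)$ and $Y=(y_1,y_2)$ we have
\begin{align*}
|X\wedge Y|^2+a_0b_0-c_0^2&=2|x_1\wedge y_1|^2+2|x_2\wedge y_2|^2,\\
a_1b_1-c_1^2&=4\langle x_1\wedge y_1,x_2\wedge y_2\rangle-\bigl(\langle x_1,y_2\rangle-\langle x_2,y_1\rangle\bigr)^2 .
\end{align*}
Adding these gives $\kappa(X,Y)\ge2|x_1\wedge y_1+x_2\wedge y_2|^2-\langle P_0P_1X,Y\rangle^2$. Take $\xi=P_0P_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Give $M_+\times S$ the product of the induced metric and $\frac12Q$. Let $g$ be the metric on $M_+$ for which $(z,s)\mapsto s^{-1}z$ is a Riemannian submersion. The fibers are the orbits of the diagonal left action of $S$. An orthogonal map $k$ normalizing the span of the $P_i$ acts isometrically by $(kz,ksk^{-1})$, so it preserves $g$.

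Let $\hat X=(X,U)$ and $\hat Y=(Y,V)$ be orthonormal horizontal vectors at $(z,1)$. Choose $\xi$ for $X,Y$ as in Lemma \ref{bound}, and let $\xi^*$ be the corresponding vertical Killing field. Then $|\xi^*|^2=\frac32$, and
\[
\langle\nabla_{\hat X}\xi^*,\hat Y\rangle=w+b,\qquad\text{where}\quad w=\langle\xi X,Y\rangle,\quad b=\pm\tfrac14Q(\xi,[U,V]).
\]
Up to sign, $w+b$ is the inner product of $\xi^*$ with O'Neill's tensor $A_{\hat X}\hat Y$. So $3|A_{\hat X}\hat Y|^2\ge2(w+b)^2$. The factor $S$ contributes the curvature $\frac18Q([U,V],[U,V])\ge2b^2$. By O'Neill's formula, the sectional curvature of the image plane is at least
\[
-w^2+2b^2+2(w+b)^2=(w+2b)^2\ge0 .\qedhere
\]
\end{proof}

\section{The Counterexamples}

Put $k=p+q$ and $l=4k$, so that $\HH^{p\times2}\oplus\HH^{q\times2}=\R^{2l}$. The traceless Hermitian quaternionic $2\times2$ matrices $T$ form a real vector space of dimension five. The maps
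\[
P_T(A,B)=(AT,-BT)
\]
span a Clifford system with $m=4$. For $z=(A,B)$ we have $\langle P_Tz,z\rangle=\operatorname{Re}\operatorname{tr}\bigl(T(A^*A-B^*B)\bigr)$. So the Clifford--Stiefel manifold of this system is $M_{p,q}$. It is an $\Sph^{l-5}$-bundle over $\Sph^{l-1}$ \cite{FKM}, and in particular it is $(l-6)$-connected. The group $G=\Sp(p)\times\Sp(q)\times\Sp(2)$ normalizes the span of the $P_T$, and $S$ is its factor $\Sp(2)$.

\begin{prop}[Polarity]\label{polar}
For the metric of Theorem \ref{D}, the action of $G$ on $M_{p,q}$ is polar, irreducible and primitive. It has type $\tilde C_2$ with multiplicities $(4p-5,4,4q-5)$.
\end{prop}

\begin{proof}
For $(A,B)\in M_{p,q}$, the matrices $A^*A$ and $B^*B$ can be diagonalized simultaneously. So every orbit contains a pair of real diagonal matrices. The pairs of this kind in $M_{p,q}$ form the flat torus $\Sigma$ given by
\[
A=\tfrac1{\sqrt2}\operatorname{diag}(\cos x,\cos y),\qquad B=\tfrac1{\sqrt2}\operatorname{diag}(\sin y,\sin x).
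\]
Multiplying a real diagonal matrix on either side by a skew-Hermitian matrix gives a matrix orthogonal to all real diagonal ones. So $\Sigma$ is a section for the induced metric. In $M_{p,q}\times S$, the submanifold $\Sigma\times\{1\}$ is then horizontal and orthogonal to the preimages of the $G$-orbits. Hence $\Sigma$ is also a flat section for the metric of Theorem \ref{D}.

An orbit is determined by the singular values of $A$. So the orbit space is the triangle $0\le x\le y\le\pi/2$, and the action is irreducible of type $\tilde C_2$. Along $x=0$ the matrix $B$ has rank one, and the normal space of the stratum is $\HH^{q-1}$. Along $y=\pi/2$ it is likewise $\HH^{p-1}$. Along $x=y$ it is the space $\R^5$ of matrices $T$. This gives the multiplicities.

At the vertex where $B=0$, the isotropy group contains $\Sp(q)$ and projects onto $\Sp(2)$. At the vertex where $A=0$, it contains $\Sp(p)$. So the action is primitive.
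\end{proof}

For the remaining part of Theorem \ref{B} we use cohomology with coefficients in $\F_3$ and the Steenrod power $\mathcal P^1$.

\begin{lem}\label{steenrod}
If $p\not\equiv q\bmod3$, then $\mathcal P^1:H^{l-5}(M_{p,q})\to H^{l-1}(M_{p,q})$ is nonzero.
\end{lem}

\begin{proof}
The complement of $M_{p,q}$ in $\Sph^{2l-1}$ deformation retracts onto the other focal submanifold $M_-$. This is the unit sphere bundle of the vector bundle $\xi$ over $\Sph^4=\{T:T^2=1\}$ with fibers $\ker(P_T-1)$ \cite{FKM}. In our case $\xi$ is the sum of $p$ copies of the quaternionic Hopf bundle and $q$ copies of its orthogonal complement in $\HH^2$. Hence $p_1(\xi)$ is $\pm2(p-q)$ times a generator.

Write $\xi=\R\oplus\xi'$. Collapsing the resulting section of $M_-$ gives the Thom space of $\xi'$. By Wu's formula, $\mathcal P^1$ multiplies its Thom class by $p_1(\xi)$. So $\mathcal P^1:H^{l-1}(M_-)\to H^{l+3}(M_-)$ is nonzero. Under Spanier--Whitehead duality this map is, up to sign, the transpose of the map in the statement.
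\end{proof}

\begin{prop}[Not a Biquotient]\label{biq}
Let $k\ge18$ be divisible by $3$, and let $Y$ be a biquotient that is homotopy equivalent to an $\Sph^{l-5}$-bundle over $\Sph^{l-1}$, where $l=4k$. Then $\mathcal P^1$ vanishes on $H^{l-5}(Y)$.
\end{prop}

\begin{proof}
Since $Y$ is $2$-connected, it is the base of a principal bundle $Q\to U\to Y$, where $Q$ and $U$ are compact simply connected Lie groups \cite[Lemma 3.1]{To}. The reduced cohomology of $Y$ is spanned by classes $x$, $y$ and $xy$, where $\deg x=l-5$ and $\deg y=l-1$.

We use the following facts about simply connected simple groups \cite{MT}. For a classical group, the mod $3$ cohomology is an exterior algebra on universally transgressive generators of odd degree. For an exceptional group, it has generators of degree at most $47$, and its only relations besides graded commutativity are $x_8^3=0$ and $x_{20}^3=0$, where these classes occur.

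The generators of $H^*(Q)$ of degree less than $l$ extend to $U$. For the classical factors this holds because $Y$ has no cohomology in positive even degrees up to $l$. For the exceptional factors it holds because $Y$ is $(l-6)$-connected and $l\ge72$. For the same reason the extensions satisfy the same relations. So they generate a subalgebra $\Lambda\subset H^*(U)$ that restricts injectively to $Q$, and surjectively in degrees less than $l$. By the Serre spectral sequence,
\[
H^*(U)=\Lambda\oplus x\Lambda\oplus y\Lambda\qquad\text{in degrees less than }l,
\]
and the image of $y$ is nonzero. All decomposable classes of degree $l-1$ lie in $\Lambda+x\Lambda$. Hence the image of $y$ in $H^*(U)$ is indecomposable.

On the other hand, the indecomposables of $H^*(U)$ in degree $l-5$ come from classical factors. Each generator of such a factor is pulled back from a special unitary group or, for $\Spin(2r)$, from the sphere $\Sph^{2r-1}$. In $H^*(\SU(r))$ one has $\mathcal P^1x_{2j+1}=j\,x_{2j+5}$. For $2j+1=l-5$ we get $j=2k-3\equiv0\bmod3$. So $\mathcal P^1x$ is decomposable in $H^*(U)$. In $H^*(Y)$ it is a multiple of $y$, and therefore it is zero.
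\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The first assertions follow from Theorem \ref{D} and Proposition \ref{polar}. If $p\equiv1$ and $q\equiv2\bmod3$, then $3$ divides $k$ but not $p-q$. For $k\ge18$, Lemma \ref{steenrod} and Proposition \ref{biq} show that $M_{p,q}$ is not homotopy equivalent to a biquotient. Finally, the quotient of a compact symmetric space by a free isometric action of a compact group is a biquotient.
\end{proof}

\end{document}
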